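\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\cx{\mathbb C}\def\P{\mathbb P}
\def\O{\mathcal O}\def\M{\mathcal M}\def\X{\mathcal X}\def\cZ{\mathcal Z}
\def\F{\mathcal F}\def\E{\mathcal E}\def\T{\mathcal T}\def\cQ{\mathcal Q}
\def\cL{\mathcal L}\def\V{\mathcal V}\def\U{\mathcal U}
\def\Si{\Sigma}\def\ep{\varepsilon}\def\fo{\mathfrak o}\def\ov{\overline}
\def\RG{R\Gamma}\def\vir{\mathrm{vir}}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\RHom}{RHom}

\title{Real stable pairs and the Real Gromov-Witten theory of local curves and 3-folds}
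\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Georgieva and Ionel computed the Real Gromov-Witten invariants of local 3-folds over a Real curve as a sum over self-conjugate partitions. We extend their formula to local curves of every odd dimension, and identify it in dimensions three and five with a count of real stable pairs. We then show that the three dimensional identity is global. The real Gromov-Witten and stable pairs series agree, with arbitrary primary insertions, on every real-oriented projective 3-fold with nef anticanonical bundle, and so on every such Fano 3-fold. On an arbitrary real-oriented projective 3-fold they agree in the homology of the real Chow variety, away from the cycles with a multiple component of negative Chern number.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Curves in a complex 3-fold can be counted as maps or as sheaves, and much of the structure of the Gromov-Witten invariants is explained by comparing the two counts \cite{MNOP,PT}. The comparison was made first for local curves, starting with \cite{BP}. Pardon \cite{Pa} then carried it to all 3-folds with nef anticanonical bundle.

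For targets with an anti-holomorphic involution, the Gromov-Witten side of the local problem was solved by Georgieva and Ionel. Let $(\Si,c)$ be a connected symmetric surface of genus $g$ and $L\to\Si$ a line bundle of degree $k$. By \cite[Theorems 1.1 and 9.13]{GI}, the $U(1)$-equivariant invariants of the Real 3-fold $N_L=L\oplus c^*\ov L$ are
\begin{equation}\label{GI}
RGW_d(g|k)=\sum_{\rho=\rho'}\ep_\rho^{\,g-1}\prod_{\square\in\rho}(ht)^{g-1-k}\,[hu]^k,
\qquad [x]=2\sinh\tfrac x2 .
\end{equation}
Here $\rho$ runs over the self-conjugate partitions of $d$, $h=h(\square)$ is the hook length, and $\ep_\rho=(-1)^{(d-r(\rho))/2}$, where $r(\rho)$ is the number of diagonal boxes. In this paper we remove the restriction on the dimension from \eqref{GI}, explain its right hand side in terms of sheaves, and prove that the resulting identity holds for compact targets.

In \S\ref{S.classes} we attach two Borel-Moore classes to a family of Real 3-folds, one from stable maps and one from stable pairs. Both live on the space of real 1-cycles. The second needs an orientation of the real locus of the stable pairs space. We construct it in \S\ref{S.or} from the twisted orientation data that orient the real maps. Its main ingredient is the mod 2 self-linking of the real part of the support.

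In \S\ref{S.local} we solve the local theories. Write $\chi$ for the holomorphic Euler characteristic of the domain of a map.

\begin{theorem}[All odd dimensions]\label{T.odd}
Let $L_1,\dots,L_r$ be line bundles of degrees $k_1,\dots,k_r$ on a connected genus $g$ symmetric surface. Let $t_1,\dots,t_r$ be the equivariant parameters and put $u_i=u\prod_{j\ne i}t_j$. With the canonical orientation of \cite{GI}, the local invariants of $N_{L_1}\oplus\dots\oplus N_{L_r}$ in degree $d$ are
\[
\sum_\chi u^{-\chi}\int_{[\ov\M^{c,\bullet}_{d}(\Si)_\chi]^\vir}\prod_{i=1}^re(-\Ind\ov\partial_{L_i})
=\sum_{\rho=\rho'}\ep_\rho^{\,g-1}\prod_{\square\in\rho}\Big((hut_1\cdots t_r)^{g-1-\sum k_i}\prod_{i=1}^r[hu_i]^{k_i}\Big).
\]
\end{theorem}

For $r=1$ this is \eqref{GI}, up to the shift by a power of $u$ used there.

\begin{theorem}[Local stable pairs]\label{T.local}
Assume that $\Si$ is connected and has no real points. For every $k$, the equivariant real stable pairs series of $N_L$ with the canonical orientation is
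\[
RPT_d(g|k)=\sum_{\rho=\rho'}\ep_\rho^{\,g-1}\prod_{\square\in\rho}(ht)^{g-1-k}(q^{-h}-q^h)^k .
\]
It equals \eqref{GI} under $q=e^{-u/2}$. Inserting the $\widehat A$-class of the virtual tangent bundle replaces $ht$ by $[ht]$. The result is the series of Theorem \ref{T.odd} for the Calabi-Yau 5-fold with $(k_1,k_2)=(k,g-1-k)$, under $u=1$, $t=t_1$ and $q=e^{-t_2/2}$.
\end{theorem}

In \S\ref{S.generic} and \S\ref{S.global} we reduce compact targets to local curves. Let $X$ be a smooth projective 3-fold with an anti-holomorphic involution and twisted orientation data. For $\beta\ne0$ and $\mu_i\in H^*(X;\Q)$, set
\begin{align*}
RGW_\beta(\mu_1,\dots,\mu_\ell)&=\sum_\chi u^{c_1(\beta)/2-\chi}\int_{[\ov\M^{\phi,\bullet}_{\ell}(X,\beta)_\chi]^\vir}\prod_i\mathrm{ev}_i^*\mu_i,\\
RPT_\beta(\mu_1,\dots,\mu_\ell)&=\sum_nq^{n-c_1(\beta)/2}\int_{[\R P_n(X,\beta)]^\vir}\prod_i\pi_*\big(\mathrm{ch}_2(F)\,\mu_i\big).
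\end{align*}
The first series counts real maps with $\ell$ conjugate pairs of marked points. Their domains may be disconnected, but no connected component is contracted. Call an effective 1-cycle \textsf{admissible} if $c_1(C)\ge0$ for each of its irreducible components $C$ of multiplicity at least 2. Our main result is the following.

\begin{theorem}[Real GW/PT correspondence]\label{T.main}
Assume that every real cycle in the class $\beta$ is admissible; this holds for all $\beta$ if $-K_X$ is nef. Then $RPT_\beta(\mu_1,\dots,\mu_\ell)$ is the expansion of a rational function of $q$, and
\[
RGW_\beta(\mu_1,\dots,\mu_\ell)=RPT_\beta(\mu_1,\dots,\mu_\ell)\qquad\text{under }q=e^{-u/2}.
\]
For arbitrary $X$ and $\beta$, the same holds with the insertions replaced by any compactly supported cohomology class on the space of admissible real cycles in the class $\beta$.
\end{theorem}

We do not prove the correspondence at non-admissible cycles on compact targets, and we do not treat descendants. The complex theorem of \cite{Pa} also excludes these cycles.

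The closest earlier work is \cite{GI} and \cite{Pa}. Formula \eqref{GI} and the Klein TQFT behind it are inputs to our proofs. Regluing along a divisor, the graph trick, and the induction on multiplicities are Pardon's, and the last goes back to Ionel and Parker \cite{IP}. What we add is the orientation, the local sheaf calculation, and the treatment of walls of real codimension one. Krefl \cite{K} considered real Donaldson-Thomas series of toric geometries, with signs chosen so that a correspondence holds. For Fano classes, Niu and Zinger \cite{NZ} expressed the Gromov-Witten side through counts of embedded curves. Our real virtual class is an elementary analogue of Levine's \cite{Le}. The orientation is modeled on Welschinger's spinor states \cite{We} and on the square root of Nekrasov and Okounkov \cite{NO}. The last assertion of Theorem \ref{T.local} is a real version of the relation between 5-folds and $K$-theoretic sheaf counts proposed in \cite{NO,BS}.

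\section{Real Gromov-Witten and stable pairs classes}\label{S.classes}

\subsection{Families and cycles}
We write $\R P$ for the fixed locus of a Real space $P$. For a complex bundle $L$ on $(X,\phi)$, put $\bar L=\phi^*\ov L$ and $N_L=L\oplus\bar L$. Invariant sections of $N_L$ are the same as sections of $L$. So the index of a real Cauchy-Riemann operator on $N_L$ is complex, and carries the \textsf{projection orientation}.

As in \cite[Definition A.1]{GI}, \textsf{twisted orientation data} $\fo=(\Theta,\psi,\mathfrak s)$ on $X$ consist of a complex line bundle $\Theta$, a homotopy class $\psi$ of Real isomorphisms $\det N_\Theta\cong K_X$, and a compatible spin structure $\mathfrak s$ on $T\R X\oplus\Theta|_{\R X}$. They orient $\R X$, and they force $c_1$ to be even on real cycles.

A \textsf{family} is a holomorphic submersion $\X\to B$ of relative dimension 3 between Real complex manifolds, not necessarily proper. It comes with an orientation of $\R B$ and with twisted orientation data for the vertical tangent bundle over $\R B$. Let $\cZ$ be the real locus of the Barlet space of compact 1-cycles in the fibers. It is locally compact and metrizable, and $v(z)=\dim_\R\R B+c_1(z)$ is locally constant on it.

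The admissible cycles form an open set. Indeed, if $z_i\to z$ and $2C_i\le z_i$, then a subsequence of the $C_i$ converges to a cycle $w$ with $2w\le z$. The real points of $z\in\cZ$, with their multiplicities, form a mod 2 cycle $\gamma(z)$ of dimension one.

We regard a Borel-Moore class on $\cZ$ as a linear functional on $H^v_c(\cZ;\Q)$. It \textsf{vanishes on} an open set $W$ if it vanishes on the image of $H^v_c(W;\Q)$.

\subsection{Real maps}\label{S.maps}
For a real stable map $f$, the data $\fo$ determine a homotopy class of isomorphisms
\begin{equation}\label{triv}
f^*(TX\oplus N_\Theta)\cong\O^{3}\oplus N_\O .
\end{equation}
Give $N_\Theta$ and $N_\O$ their projection orientations. Treat $\O^3$ as in \cite[Appendix]{GI}: one summand cancels the orientation sheaf of the real Deligne-Mumford space, and the other two are oriented as twice a bundle. This orients the real moduli spaces \cite{GZ1,GZ2}.

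For connected domains of genus $a$, our orientation is $(-1)^{a(a-1)/2}$ times that of \cite{GZ2}, by Lemma 3.1 there. For a doublet $C\sqcup\ov C$, the proofs of \cite[Lemmas 3.1, 3.2]{GI} show that it is
\begin{equation}\label{dblGW}
(-1)^{\chi(\O_C)+\deg\bar\Theta|_C}
\end{equation}
times the complex orientation. On unions of connected domains and doublets we take the product orientation. Pushing the virtual classes forward to $\cZ$ with the weights $u^{c_1/2-\chi}$ gives a class $RGW$ with values in $\Q((u))$.

\subsection{Real stable pairs}
A stable pair $I=[\O\to F]$ is a pure sheaf $F$ with compact one-dimensional support, together with a section whose cokernel is finite. The pairs with $\chi(F)=n$ form a space $P_n$ which is proper over the cycle space. Over a compact set of cycles it is empty for $n\ll0$. It has a perfect obstruction theory relative to $B$, with tangent complex $T=\RHom(I,I)_0[1]$ \cite{PT,HT}. All of this is compatible with the involution.

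\begin{rem}
As in \cite{Pa}, we use these facts for analytic families, while \cite{PT,HT} state them for algebraic ones. The translation is as follows. Near a given cycle, choose a union $D$ of small transverse discs meeting every component. Then $\O(D)$ is relatively ample on each finite order thickening of the family of supports. Boundedness and properness are therefore statements about a projective morphism. The sheaves $F$ are quotients of $\O(-mD)^N$, and $P_n$ is built from the analytic relative Quot space \cite{Po} in the usual way. The truncated Atiyah class is given by the same local formulas, and the axioms of an obstruction theory are checked over Artin rings.
\end{rem}

\begin{lemma}\label{L.vfc}
Let $P\to B$ be a Real complex space with a Real relative perfect obstruction theory. An orientation of its tangent complex over $\R P$ determines an integral Borel-Moore class $[\R P]^\vir$. This class is compatible with open subsets, products and base change, and it satisfies the localization formula for $U(1)$-actions.
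\end{lemma}

\begin{proof}
A relatively compact part of $\R P$ has an invariant Stein neighborhood \cite[Chapter III]{GMT}. Embed it equivariantly, with ideal $J$, in a Real Stein manifold $M$ which is smooth over $B$. By Cartan's theorems, the obstruction theory is represented by a map from $[V^\vee\to\Omega_{M/B}|_P]$ to $[J/J^2\to\Omega_{M/B}|_P]$. Here $V$ is locally free, the map is onto in degree $-1$, and it is the identity in degree 0. Extend $V$ to $M$ and lift this surjection. After shrinking $M$, we obtain a Real section $s$ of $V$ with zero scheme $P$. Define $[\R P]^\vir$ by capping $[\R M]$ with the pullback by $s$ of the Thom class of $\R V$.

For fixed $M$, two such pairs $(V,s)$ are related near $P$ by a bundle isomorphism which respects the identifications with the tangent complex. Enlarging $M$ adds a transverse summand to $s$. So the class is well defined, and its properties are those of Thom classes. In the presence of a $U(1)$-action all choices can be averaged, and the localization formula on $\R M$ applies.
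\end{proof}

\begin{rem}\label{R.cone}
The graphs of $\tau s$ converge, as $\tau\to\infty$, to a subanalytic conic cycle in $\R V|_{\R P}$. It is invariant under translation by the image of $ds$. Suppose that $P$ is compact of virtual dimension zero. Then $\deg[\R P]^\vir$ is the intersection number of this cone with the graph of any smooth section. The intersection points and their multiplicities depend only on the induced section of the obstruction sheaf. For a generic section there are finitely many of them.
\end{rem}

With the orientation of \S\ref{S.or} and the weights $q^{n-c_1/2}$, we obtain a class $RPT$ on $\cZ$ with values in $\Q((q))$. Both $RGW$ and $RPT$ have the following properties.
\begin{enumerate}[(P1)]
\item They are local near the supports of the cycles, and compatible with base change. In particular, the class of a subfamily is the Gysin restriction of the class of the family.
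\item Near a disjoint union $z_1+z_2$, the class is the cross product of the classes near $z_1$ and $z_2$, restricted to the diagonal of $B\times B$.
\item Changing $\mathfrak s$ by $e\in H^1(\R X;\Z/2)$ multiplies the class near $z$ by $(-1)^{e(\gamma(z))}$.
\item The localization formula holds for the fiberwise $U(1)$-action on $N_L\to\Si$.
\end{enumerate}
For pairs, these follow from Lemma \ref{L.vfc} and Proposition \ref{P.or}. For maps, (P3) is \cite[Corollary 5.7]{GZ1}. The others are the standard formal properties of the virtual classes of \cite{GZ1}, which we take as part of the foundations of the theory. The localized expression in (P4) is the definition of the local invariants in \cite{GI}.

\section{Orienting real stable pairs}\label{S.or}

For a bounded complex $H$ of real vector spaces, let $|H|$ be the set of orientations of $\det H$, graded by the parity of $\chi(H)$. It is additive in exact triangles, so we write complexes as virtual sums. For a Real sheaf, $\RG$ denotes the invariant part of its cohomology.

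A complex structure orients $H$. For a vector space, a metric gives a bijection $|H|\cong|H^\vee|$ which is compatible with exact sequences. It therefore extends to complexes, continuously in families, and orients $H-H^\vee$. We call this the \textsf{metric orientation}. If $H$ is complex and $H^\vee$ is its complex dual, the metric orientation is $(-1)^{\chi_\cx(H)}$ times the complex one.

\subsection{Framings}
Let $Z$ be a compact Real analytic curve, possibly nonreduced, and let $F$ be a pure Real sheaf on it with cycle $z$. Let $A,A'$ be Real holomorphic bundles on $Z$ of the same rank, with a Real holomorphic identification $\det A=\det A'$. A \textsf{framing} is a stable homotopy class of isomorphisms of positive determinant between their real parts over $\R Z$.

\begin{lemma}\label{L.frame}
A framing determines a bijection $|\RG(F\otimes A)|\cong|\RG(F\otimes A')|$. It is additive in $F$ and in $(A,A')$, and continuous in flat families. Changing the framing by $e\in H^1(\R Z;\Z/2)$ multiplies it by $(-1)^{e(\gamma(z))}$.
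\end{lemma}

\begin{proof}
Choose an ample Real divisor without real points. By the Stone-Weierstrass theorem, the framing is represented by a Real map $\sigma:A\to A'$ with poles on this divisor, which is invertible generically and at all real points. Replacing $\sigma$ by $\sigma\oplus(\det\sigma)^{-1}$, we may assume that $\det\sigma=1$.

Then $\sigma(F\otimes A)$ and $F\otimes A'$ are two lattices in one sheaf of meromorphic sections. They differ at finitely many points, none of them real. Their relative length at each point is zero because $\det\sigma=1$ \cite[Appendix A.2]{F}. Hence $\RG(F\otimes A')-\RG(F\otimes A)$ is a sum over conjugate pairs $\{p,\bar p\}$ of complex virtual spaces of dimension zero. Give them the complex orientation. As the dimension is zero, it does not matter whether $p$ or $\bar p$ is used.

This is additive. In a family, $\sigma$ extends to the nearby fibers if the pole order is large. The local terms then form perfect complexes with complex structures, so the bijection is continuous. Two choices of $\sigma$ are joined by a piecewise linear path of such choices. To see this, approximate a homotopy over $\R Z$, and note that invertibility at one chosen non-real point of each component fails only in real codimension two. So the bijection depends only on the framing.

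The ratio of the bijections of two framings is additive in $F$. It does not change when $F$ is modified at finitely many points. We may thus take $F$ to be the structure sheaf of the normalization of a real component. On a smooth curve, the framing extends to a smooth Real isomorphism of determinant one. Interpolating between the two $\ov\partial$-operators and using continuity identifies our bijection with the one of \cite[\S5]{GZ1}. The last claim is then \cite[Corollary 5.7]{GZ1}.
\end{proof}

The lemma applies to a perfect complex of rank zero with trivialized determinant, by taking its even and odd parts.

\subsection{The orientation}
The triangle $I\to\O\to F$ and Serre duality give $T=\RG(F)-\RG(FK)^\vee-\RHom(F,F)$, where $FK=F\otimes K_X$. We rewrite this as
\begin{equation}\label{T}
T=\big(\RG(FK)-\RG(FK)^\vee\big)-\RG(FK)\otimes_\R\cx+\RG\big(F\otimes(\O\oplus K_X)\big)-\RG(F\otimes F^\vee),
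\end{equation}
where $F^\vee$ and the last tensor product are derived. The first term has the metric orientation and the second has the complex one.

For the other two, let $Z$ be the support of $F$. The finite graph $\R Z$ has a neighborhood $U\subset\R X$ which is a union of orientable handlebodies. Choose an orientation preserving embedding $j:U\to\R^3$.

\smallskip
\noindent{\sc The third term.} Give $\Theta|_Z$ a holomorphic structure for which $\psi$ has a holomorphic representative. Changing a holomorphic structure by $a\in H^1(Z,\O)$ changes that of $\det N_\Theta$ by $a+\bar a$. So, by the exponential sequence, such structures exist, form a connected set, and extend to nearby curves in a family. The embedding $j$ gives a spin structure on $U$. Together with $\mathfrak s$, it gives one on $\Theta|_U$, and hence a framing of $(\O\oplus K_X,N_\Theta)$. Orient the third term by Lemma \ref{L.frame} and the projection orientation of $\RG(F\otimes N_\Theta)$.

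\smallskip
\noindent{\sc The fourth term.} The complex $F^\vee$ is acyclic off $Z$, which has codimension two. So it has rank zero and its determinant is canonically trivial. Its real part is an oriented virtual bundle on $U$, trivialized off $\R Z$. Extend it by zero along $j$. On $\R^3$ it has a unique framing. Restrict this framing to $\R Z$ and apply Lemma \ref{L.frame}.

\smallskip
Finally, multiply the resulting orientation of $T$ by $\eta^n$. Here $\eta=\pm1$ is a universal constant which absorbs the sign conventions in Serre duality. We fix it by requiring that a real sphere without real points, with normal bundle $\O(-1)^2$, has the same sign as a pair and as a map.

\begin{prop}\label{P.or}
This orientation is independent of $U$ and $j$, continuous in families, multiplicative for disjoint supports, and satisfies {\rm(P3)}. If $F=F_1\oplus\phi^*\ov{F}_1$ with disjoint supports, it is
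\begin{equation}\label{dblPT}
(-1)^{\chi(F_1)+\deg\bar\Theta|_{[F_1]}}
\end{equation}
times the complex orientation of the tangent complex at $F_1$.
\end{prop}

\begin{proof}
Put $\gamma=\gamma([F])$. At a general real point of a component of multiplicity $m$, the class of $F^\vee$ is $m$ times the Koszul class of the normal plane. Its relative class $w_2$ is therefore dual to $\gamma$. So on a loop $\gamma'\subset U\setminus\R Z$, the framing defined by $j$ differs from the tautological one by the linking number $\mathrm{lk}(j\gamma',j\gamma)$ mod 2.

Let $j'$ be a second embedding, and let $e$ be the difference of the two spin structures. The difference $b$ of the two linking numbers is a symmetric bilinear form on $H_1(U;\Z/2)$. The two framings differ by $b(\cdot,\gamma)$, so the fourth term changes by $(-1)^{b(\gamma,\gamma)}$. Now $b(\gamma,\gamma)$ is linear in $\gamma$. For a knot it is the difference of the two Seifert framings mod 2, which is $e(\gamma)$. The third term also changes by $(-1)^{e(\gamma)}$, by Lemma \ref{L.frame}. So $j$ does not matter, and neither does $U$, since we may shrink it.

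The pair $(U,j)$ serves for all nearby sheaves, which gives continuity. For disjoint supports, embed the two parts of $U$ in disjoint balls; each of the four rules is then multiplicative. A change of $\mathfrak s$ affects only the third term, which gives (P3). In the last statement, the first two terms of \eqref{T} each contribute $(-1)^{\chi(F_1K)}$. The third contributes $(-1)^{\chi(F_1\otimes\bar\Theta)}$ and the fourth contributes $+1$.
\end{proof}

\section{Solving the local theories}\label{S.local}

\subsection{Maps in all odd dimensions}

\begin{proof}[Proof of Theorem \ref{T.odd}]
Let $b$ be the dimension of the real moduli space, so that $-\chi=b/2+d(g-1)$. Put $y=ut_1\cdots t_r$, and write $c_x$ for the Chern polynomial. The left hand side is $y^{d(g-1)}\prod_it_i^{-dk_i}$ times
\begin{equation}\label{I}
\sum_\chi y^{b/2}\int\prod_ic_{1/t_i}(-\Ind\ov\partial_{L_i}).
\end{equation}
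Define \eqref{I} for relative moduli spaces too. When the target is split along a pair of conjugate circles, the virtual classes split with the usual weights $\zeta(\lambda)$ \cite[Theorem 0.2]{GI2}. The index bundles change by trivial bundles, and $b$ is additive. So the series \eqref{I} satisfy the splitting formula \cite[Theorem 4.1]{GI} with $t=1$.

A trivial $L_i$ contributes the factor 1 to \eqref{I}. Indeed, $\Ind\ov\partial_\O$ is a complexification, so its odd Chern characters vanish rationally. The even ones of positive degree vanish by Mumford's relation.

For each $i$, split off a pair of conjugate spheres, one of which carries the whole degree of $L_i$. Take the other bundles to be trivial on this pair. It contributes the level $(k_i,0)$ cap of \cite{GI}, evaluated at $(u,t)=(u_i,1)$ and divided by $u_i^{dk_i}$. By \cite[Lemma 9.2]{GI}, its coefficient at the idempotent of a self-conjugate $\rho$ is $\prod_\square([hu_i]/hu_i)^{k_i}$. What remains is the level 0 genus $g$ surface with $r$ inputs. By \cite[\S7 and Corollary 9.7]{GI}, it vanishes on idempotents unless they all correspond to one self-conjugate $\rho$. In that case it equals $(\ep_\rho\prod_\square h)^{g-1}$. Multiplying these factors gives the formula.
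\end{proof}

\subsection{Doublets}
From now on $\Si$ has no real points, and $Y$ is the total space of $N=N_L$. Put $\Theta_\Si=\Theta\otimes L$. An isomorphism of complex bundles $L\oplus\Theta\cong\Theta_\Si\oplus\O$ matches twisted orientation data on $Y$ with twisted orientation data $\fo$ on $\Si$. By \eqref{triv}, our orientation then becomes the product of the orientation of \cite{GI} and the complex orientation of $\Ind\ov\partial_L$. For connected $\Si$, the Gromov-Witten series of $Y$ is therefore $\ep_\fo^d$ times \eqref{GI}, where $\ep_\fo$ is the sign of the identity map of $\Si$ \cite[Corollary 6.5]{GI}. The canonical orientation is the case $\ep_\fo=1$.

Let $\Si=C\sqcup\ov C$ be a doublet, with $C$ of genus $a$ and $Y|_C=L_1\oplus L_2$ of degrees $k_1,k_2$. Let $GW(u)$ and $PT(q)$ be the complex series of $Y|_C$ in degree $d$, for the weights $(t,-t)$. Put $\kappa=c_1(dC)$. By \eqref{dblGW} and \eqref{dblPT}, the two real series are $u^\kappa GW(iu)$ and $q^{-\kappa}PT(-q^2)$, multiplied by the same sign $(-1)^{d\deg\bar\Theta|_C}$. By Monavari's calculation \cite{Mo}, the fixed pairs whose generic transverse ideal is the monomial ideal $\rho$ contribute
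\begin{equation}\label{Mo}
(-1)^{dk_2}\,q^{(k_2-k_1)c_\rho}\prod_{\square\in\rho}(ht)^{2a-2-k_1-k_2}(q^{-h}-q^h)^{k_1+k_2}
\end{equation}
to $q^{-\kappa}PT(-q^2)$, where $c_\rho$ is the total content. By \cite{BP}, the sum of \eqref{Mo} over all $\rho\vdash d$ is $u^\kappa GW(iu)$ under $q=e^{-u/2}$. This is the complex correspondence for local curves. So the two real series agree for doublets.

\subsection{Connected curves}
Let $\Si$ be connected. Choose a holomorphic structure on $\Theta_\Si$ with $\det N_{\Theta_\Si}\cong K_\Si$. For a pair on $Y$, let $\F$ be the pushforward of $F$ to $\Si$, and let $\E=\End\F$. The Koszul resolution of $F$ by the pullback of $\F\otimes\Lambda^\bullet N^\vee$ gives $T=\RG(\Si,\T)$, where
\begin{equation}\label{ADHM}
\T=\big[\E\longrightarrow\F\oplus(\F^\vee\otimes\Lambda^2N)\oplus(\E\otimes N)\longrightarrow\E\otimes\Lambda^2N\big]
\end{equation}
is the ADHM complex, in degrees $-1,0,1$ \cite{Di}. It is self-dual with values in $\Lambda^2N$.

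The canonical trivialization of $\det F^\vee$ does not change when the Higgs field of $\F$ is scaled to zero, since an invertible polynomial is constant. So the last term of \eqref{T} is oriented by $1_\E\otimes\sigma$, for one fixed Real meromorphic isomorphism $\sigma:\O\oplus\Lambda^2N\to N$.

We will use the following \textsf{locality principle}. Suppose that $\F$ or $L$ is modified at finitely many points, with $\Theta_\Si$ fixed. Then each term of \eqref{T}, and each of its weight spaces, changes by a virtual vector space supported at these points. All of these points are non-real. Each of our orientation rules changes by an orientation of that space which depends only on the germs of the data there.

A $U(1)$-fixed pair is an extension of a finite sheaf by the structure sheaf of a thickening of $\Si$ along a monomial ideal $\rho$. The involution exchanges $L$ and $\bar L$, so a real pair has $\rho=\rho'$. Let $\cQ_j$ be the real fixed locus on which the finite sheaf has length $2j$. The locus $\cQ_0$ is a single point, with
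\[
\F=\bigoplus_{(i,i')\in\rho}L^{-i}\bar L^{-i'},\qquad n-\tfrac12c_1=-k\sum_\square h .
\]
Off the finite sheaf, $\T$ is a bundle with fiber $T_\rho\mathrm{Hilb}(\cx^2)$. Its weights are $\pm h(\square)$, so none is zero. Hence the fixed part of $\T$ is supported on the finite sheaf. The space $\cQ_j$, with its obstruction theory, is therefore locally a product over the clusters of a configuration in $\mathrm{Sym}^j(\Si/c)$. It has virtual dimension zero, by self-duality.

Orient the moving part of $T$ by its positive weights. At $\cQ_0$, a box with arm $a$ and leg $l$ contributes $\chi(L^{a+1}\bar L^{-l})=k(a-l)+k+1-g$ to the rank in weight $h$. The terms $a-l$ cancel between transposed boxes. These ranks are the same on every $\cQ_j$. Indeed, self-duality and the involution show that the local corrections at $x$ and $c(x)$ are opposite. So $\rho$ contributes
\begin{equation}\label{contr}
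\varsigma_\rho\,q^{-k\sum h}\,Z_\rho(q)\prod_\square(ht)^{g-1-k},
\qquad Z_\rho=\varsigma_\rho\sum_jq^{2j}\deg[\cQ_j]^\vir=1+O(q^2),
\end{equation}
where $\varsigma_\rho$ is the sign of $\cQ_0$. Inserting $\widehat A$ replaces $ht$ by $[ht]$, because the fixed loci have virtual dimension zero.

\begin{lemma}\label{L.Z}
$Z_\rho=\prod_\square(1-q^{2h})^k$.
\end{lemma}

\begin{proof}
We use a factorization argument in the spirit of \cite{Li}. By locality, $\varsigma_\rho$ times the orientation of $\cQ_j$ is a product of orientations defined locally on $\Si/c$. Fix $J$ and small numbers $\epsilon_1<\dots<\epsilon_J$. Say that a configuration \textsf{splits at scale} $\epsilon$ if it is a union of two nonempty parts at distance greater than $\epsilon$.

We choose sections $\tau_j$ as in Remark \ref{R.cone}, for $j\le J$, by induction. We require that $\tau_j$ meets the cone in finitely many points, and that it is the product of the earlier sections wherever the configuration splits at scale $\epsilon_j$. These products already define such a section on the open set of configurations which split at scale $\epsilon_{j-1}$. That set contains the closure of the set where $\tau_j$ is prescribed. So we can extend with a cutoff function and perturb generically away from this closure.

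Call an intersection point an \textsf{atom} if it does not split at scale $\epsilon_J$. The intersection points are then exactly the sets of atoms at mutual distance greater than $\epsilon_J$, and their multiplicities multiply. Therefore, up to order $q^{2J}$, the series $\log Z_\rho$ is a sum over the multisets of atoms which are connected at scale $\epsilon_J$. The coefficient of a multiset depends only on the multiplicities of its atoms and on which of them are within distance $\epsilon_J$ of each other. Each such multiset has diameter at most $J\epsilon_J$.

Now pull all the data back to the doublet $\Si\times\{\pm\}$, with the involution $(x,\pm)\mapsto(c(x),\mp)$. Its quotient is a double cover of $\Si/c$, and each connected multiset has exactly two lifts. So the normalized series of $\rho$ on this doublet is $Z_\rho^2$, up to order $q^{2J}$. By \eqref{Mo} with $k_1=k_2=k$, that series is $\prod_\square(1-q^{2h})^{2k}$. Since $J$ is arbitrary, the lemma follows.
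\end{proof}

\subsection{The sign}
It remains to find $\varsigma_\rho$. By locality, replacing $L$ by $L(x)$ multiplies it by a sign which depends only on $\rho$. We can compute this sign on a doublet with $x\in C$, and \eqref{Mo} shows that it is $+1$. So we may assume that $L=\Theta_\Si$. Then $\Theta$ and $K_Y$ are trivial, $\Lambda^2N=K_\Si=K$, and the two middle terms of \eqref{T} cancel.

The parities of $n$ and $\chi(\E)$, and of the Euler characteristics of the weight zero parts $\F_0$ and $\E_0$, all equal that of $d(g-1)$. We write $\doteq$ for equality up to a factor $\eta_0^{d(g-1)}$, where $\eta_0$ is a universal sign.

For a Real bundle $\V$ with a nondegenerate symmetric form, Serre duality gives $\RG(\V\oplus\V K)$ a metric orientation. Let $s(\V)$ be the sign with which $1\otimes\sigma$ carries it to the projection orientation of $\RG(\V\otimes N)$. Put $s=s(\O)$.

\begin{lemma}\label{L.sign}
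$\varsigma_\rho\doteq s^d\,\ep_\rho^{\,g-1}$.
\end{lemma}

\begin{proof}
Two unimodular lattices in one meromorphic quadratic bundle have relative length zero at each point. So $s(\V)$ depends only on the generic fiber of $\V$. It is multiplicative, and reversing the form on $\O$ multiplies it by $(-1)^{g-1}$. The bundle $\F$ is generically trivial, and the trace form on $\End\R^d$ has $\binom d2$ negative directions. Hence
\[
s(\E)=s^d(-1)^{(g-1)\binom d2}.
\]
Up to this sign, $T$ has the metric orientations for $\F$ and $\E$ and the projection orientation for $\E\otimes N$. The metric orientations respect the weight decomposition. Each weight space of $\E\otimes L$ has index zero, since the weight spaces $\E_w$ and $\E_{-w}$ are both dual and conjugate. So the fixed part of $T$ is oriented by the same three rules.

At $\cQ_0$, the fixed part of \eqref{ADHM} is an exact sequence
\[
0\to\E_0\to\mathcal S\to\E_0K\to0,\qquad\mathcal S=\F_0\oplus\F_0^\vee K\oplus(\E\otimes N)_0 .
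\]
The bundle $\mathcal S$ has a $K$-valued symplectic form, for which $\E_0$ is Lagrangian. All terms are sums of powers $K^i$, the maps are constant, and the form pairs $K^i$ with $K^{1-i}$. So $\E_0$ has a Real Lagrangian complement. The form gives $H^1(\mathcal S)=H^0(\mathcal S)^\vee$, and a metric on $H^0(\mathcal S)$ then gives a reference orientation of $\RG(\mathcal S)$.

On $(\E\otimes N)_0$ the reference orientation is the projection orientation, because the pairing is invariant under rotation of $N$. On a summand $\cL\oplus\cL^\vee K$, the metric orientation differs from the reference one by $\eta_1^{h^0(\cL)}\eta_2^{h^1(\cL)}$, with universal signs $\eta_1,\eta_2$. When a line in $H^0(\cL)$ cancels against a line in $H^1(\cL)$, the differential is a hyperbolic symmetric form, of negative determinant. Continuity of the metric orientation therefore gives $\eta_1\eta_2=-1$. It follows that
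\[
\varsigma_\rho\doteq s(\E)\,(-1)^{h^1(\F_0)+h^1(\E_0)}.
\]
In $\E_0=\bigoplus_w\End\F_w$, the terms $w$ and $-w$ are conjugate, so only $\End\F_0$ affects the parity. With $r=r(\rho)$ we have
\[
\F_0=\bigoplus_{i=0}^{r-1}K^{-i},\qquad
\End\F_0=\F_0\oplus\mathcal P\oplus\mathcal P^\vee K,\qquad
\mathcal P=\bigoplus_{i=1}^{r-1}(K^i)^{\oplus(r-i)} .
\]
So $h^1(\F_0)+h^1(\E_0)\equiv\chi(\mathcal P)\equiv(g-1)\binom r2$ mod 2. Finally, $\binom d2+\binom r2\equiv\frac{d-r}2$ mod 2.
\end{proof}

\begin{lemma}\label{L.one}
There is a universal sign $\eta_0$ such that $s=\eta_0^{g-1}\ep_\fo$.
\end{lemma}

\begin{proof}
Pinch a pair of conjugate circles of $\Si$ to nodes $p,\bar p$. The sign $s$ is defined on the nodal curve by using the dualizing sheaf $\omega$, and it is constant in the degeneration. By \cite[Theorem 4.1]{GI} in degree one, $\ep_\fo$ is the product of the signs of the pieces of the normalization. By \cite[Lemma 3.1]{GI}, a marked doublet $A\sqcup\ov A$ has sign $(-1)^{m+\ell}$. Here $m=\deg L|_{\ov A}$, and $\ell$ is the number of positive marked points on $\ov A$.

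{\sc Case 1.} Let $g=2a+1$. Take the nodal curve $A\cup\ov A$, with $A$ of genus $a$. Then $\ell=1$ and $\ep_\fo=(-1)^{m+1}$. For a Real bundle $\V$ we have $\RG(\V)=\RG(A,\V)-\V_p$. The right hand side has a complex orientation, which is preserved by $\sigma$. For $\V=N$, the projection orientation differs from it by $(-1)^{\chi(\ov A,L)-1}=(-1)^{m+a}$. Next,
\[
\RG(\O)=\RG(A,\O)-\O_p,\qquad\RG(\omega)=\RG(A,\omega_A)+\omega_{\bar p},
\]
where subscripts denote fibers. Serre duality pairs the first summands bilinearly and the second ones sesquilinearly. So the metric orientation differs from the complex one by $(-1)^{1-a}$. Thus $s=(-1)^{m+1}=\ep_\fo$.

{\sc Case 2.} Let $g=2a$. Take the nodal curve $A\cup S\cup\ov A$, where $S$ is a sphere without real points. Then $\RG(\V)=\RG(S,\V)+\RG(A,\V)-\V_p$. As in Case 1, the terms on $A$ contribute $(-1)^m$ to $s$, up to a constant sign. So $s$ and $\ep_\fo$ are both $(-1)^m$ times a sign which depends only on the data on $S$. Their ratio can therefore be computed for $a=0$. On a sphere there are two choices $\pm\psi$ of data, and exchanging them reverses both $s$ and $\ep_\fo$. So the ratio is a constant $\eta_0$.
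\end{proof}

\begin{proof}[Proof of Theorem \ref{T.local}]
Lemmas \ref{L.sign} and \ref{L.one} give $\varsigma_\rho\doteq\ep_\fo^d\ep_\rho^{g-1}$. By the choice of $\eta$, equality holds for $(d,g)=(1,0)$, and so it holds always. Substitute this and Lemma \ref{L.Z} in \eqref{contr}.
\end{proof}

We have also shown that the two series of $Y$ agree for all twisted orientation data, since both carry the factor $\ep_\fo^d$.

\section{Generic families}\label{S.generic}

This section adapts the generic transversality of \cite{Pa} to Real families. A real curve is \textsf{unobstructed} in a family if its linearized real Cauchy-Riemann operator, including the variations of the domain and of the point of $\R B$, is onto. A cycle is \textsf{elementary} if its support is smooth and its multiple components have $c_1=0$.

\begin{defn}
A family is \textsf{generic} on an open set $W\subset\cZ$ if
\begin{enumerate}[(i)]
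\item every smooth support of a cycle in $W$ is unobstructed;
\item $\dim W\le v$, and the non-elementary cycles in $W$ are covered by countably many compact sets of dimension less than $v$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{L.dim}
Assume that the family is generic on $W$. A class which vanishes near every elementary cycle of $W$ vanishes on $W$. Moreover, $H^v_c(W)\to H^v_c(W')$ is onto for every closed $W'\subset W$.
\end{lemma}

\begin{proof}
The group $H_c^{v+1}$ vanishes on all open subsets of $W$. This gives the second claim. Let $O$ be the set of points near which the class vanishes. By Mayer-Vietoris, the class vanishes on $O$. By the countable sum theorem, $W\setminus O$ has dimension less than $v$. So $H^v_c(O)\to H^v_c(W)$ is onto.
\end{proof}

\begin{prop}\label{P.generic}
Let $K\subset\cZ$ be a compact set of admissible cycles, and let $|K|\subset\X$ be the union of their supports. Let $D$ be a Real effective divisor near $|K|$ which meets every component of every cycle of $K$ in a nonempty finite set. Assume that $|K|\cap D$ has a Stein neighborhood. Then a neighborhood $\X_0$ of $|K|$ has a holomorphic Real deformation $\X_a\to B$, with $a$ in a small ball of $\ell^1$, such that near $K$:
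\begin{enumerate}[(i)]
\item each embedded nodal real curve is unobstructed over $B\times A$, for some finite dimensional Real subspace $A\subset\ell^1$;
\item for each finite dimensional Real subspace $A$ and a residual set of real $a$, the family over $B\times(A+a)$ is generic.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal N$ be an invariant Stein neighborhood of $|K|\cap D$. Choose an invariant function $\varrho\ge0$ with zero set $D$, and a relatively compact invariant neighborhood $\U$ of $|K|$, such that $\ov\U\cap\{\varrho\le4\}\subset\mathcal N$. Take a countable set of Real vertical vector fields on $\mathcal N$ with poles on $D$, whose span is dense for each pole order. Scale them to have norm at most 1 on a fixed neighborhood of $\ov\U\cap\{1\le\varrho\le4\}$. List them as $\xi_1,\xi_2,\dots$, each one infinitely often. For small $a\in\ell^1$ the limit
\[
\Phi_a=\lim_{i\to\infty}\exp(a_i\xi_i)\circ\dots\circ\exp(a_1\xi_1)
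\]
exists there and is holomorphic in $a$. Glue $\U\cap\{\varrho>2\}$ to $\U\cap\{\varrho<3\}$ by $\Phi_a$. The graph of the gluing is closed, so the result $\X_a$ is Hausdorff. The orientation data extend by homotopy. We work on the open set of admissible cycles all of whose components have positive intersection with $D$.

Let $f:C\to\X_a$ be the normalization of the support of such a cycle, or an embedded nodal curve. Let $E$ be an effective divisor on the smooth part of $C$. We claim that the variations of $a$ span $H^1(C,f^*T_{\X_a/B}(-E))$.

Along the indices with $\xi_i=\xi$, the derivative of $\Phi_a$ in $a_i$ tends to $\xi$. A functional on $H^1$ is a section $\theta$ of $f^*\Omega^1_{\X_a/B}\otimes\omega_C(E)$. Its value on the cocycle $\xi$ is the sum of the residues of $\theta(\xi)$ over the inner region $\{\varrho<3\}$. Suppose that $\theta\ne0$ on a component of $C$, and choose $x\in f^{-1}(D)$ on that component. Since $f$ is generically injective, germs of vector fields at $f(x)$ with poles on $D$ pull back to arbitrary meromorphic germs on the branches through $f(x)$. So one of them has nonzero residue at $x$ and at no other branch. The residues depend only on finite jets at finitely many points, and these can be prescribed on the Stein manifold $\mathcal N$. So $\theta$ is nonzero on some $\xi$. This proves the claim. The fields are Real, so they also span the real part of $H^1$. In particular (i) holds.

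By the claim, the universal moduli space of generically injective real maps from smooth domains is a Banach manifold, and jet evaluations on it are submersive. By the Sard-Smale theorem, for residual $a$ these maps form manifolds of dimension $b+c_1(C)$, where $b$ is the dimension of the real base. The maps which are not embeddings lie in the images of manifolds of smaller dimension. For double points there are three cases: two real points with the same image, a point with the same image as its conjugate, and any other two non-real points with the same image. They involve $2,2,4$ parameters and $3,3,6$ conditions respectively. A critical point involves 1 parameter and 3 conditions, or 2 and 6.

The cycles $\sum d_iC_i$ with fixed multiplicities are parametrized, locally injectively, by these manifolds. Their dimension is $v-\sum(d_i-1)c_1(C_i)$. By admissibility this is at most $v$, with equality only if all multiple components have $c_1=0$. This gives (ii).
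\end{proof}

We apply the proposition as follows. Choose $a$ such that all the points $a/m$, $m\ge1$, lie in the residual set. A class $\alpha\in H^v_c$ supported near $K$ extends over a small interval of the line $\R a$, with proper support. By (P1), its pairings with $RGW$ and $RPT$ are constant on this interval. So they can be computed in a generic family arbitrarily close to the given one. We refer to this as \textsf{perturbing} the family.

\section{The Real GW/PT correspondence}\label{S.global}

Let $\Lambda=\Q((u))\times\Q((q))$. Let $\Delta\subset\Lambda$ be the subring of pairs $(R(e^{-u/2}),R(q))$ with $R$ a rational function. Denote by $\delta$ the class $(RGW,RPT)$ with its values taken in the vector space $\Lambda/\Delta$. We must show that $\delta$ vanishes on the admissible cycles.

A \textsf{core} is a cycle $dC$ with $(d-1)c_1(C)=0$, where $C$ is a reduced real curve which is irreducible over $\R$. We require $C$ to be smooth, or to have a single node, which is an isolated real point. Its genus is $g=1-\chi(\O_C)\ge-1$. An elementary cycle is a disjoint union of smooth cores. By (P2), and because $\Delta$ is a ring, $\delta$ vanishes near such a union if it vanishes near each of the cores.

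\begin{prop}\label{P.core}
In every family, $\delta$ vanishes near every smooth core.
\end{prop}

\begin{proof}
We use induction on $(d,g)$ in the lexicographic order. Let $dC$ be a core of genus $g$, possibly nodal, in a fiber $X$. Let $\M$ be a small neighborhood of $C$ in the space of embedded real curves of the family. If $C$ is unobstructed, $\M$ is a manifold of dimension $v$, oriented as in \S\ref{S.maps}. The map $C'\mapsto dC'$ identifies $\M$ with a closed subset $d\M$ of a neighborhood $W$ of $dC$.

\smallskip
{\sc Step 1.} \emph{If $W$ is small, $\delta$ vanishes near each elementary cycle of $W\setminus d\M$.}
Each real component of a nearby cycle is close to a multiple of $C$. So either all its multiplicities are less than $d$, or it is $dC'$ with $C'$ close to $C$. Let $C'$ be smooth and tend to $C$. By properness, a subsequence of the pairs $\O\to\O_{C'}$ with $\chi(\O_{C'})\le\chi(\O_C)$ converges to a pair with cycle $C$. That pair contains $\O_C$, so it equals $\O_C$, and $C'\in\M$. Hence any $C'\notin\M$ has genus less than $g$. The inductive hypothesis now applies.

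\smallskip
{\sc Step 2.} \emph{If $C$ is unobstructed, then $\delta=\lambda\,[d\M]$ near $dC$ for some $\lambda\in\Lambda/\Delta$.}
Apply Proposition \ref{P.generic} with $K=\{dC\}$, taking for $D$ small conjugate transverse discs. Take $\M$ to be a ball; it remains a ball under small perturbations. Let $\alpha\in H^v_c(W)$ vanish on $[d\M]$, and perturb the family. By Step 1 and Lemma \ref{L.dim}, $\delta$ then vanishes on $W\setminus d\M$. So it is a multiple of $[d\M]$, and $\delta(\alpha)=0$. This proves the claim.

\smallskip
{\sc Step 3.} \emph{The constant $\lambda$ can be chosen to depend only on the germ $(X,C)$, and it is then a deformation invariant.}
The difficulty is that $[d\M]$ may vanish on $W$. Call a family \textsf{faithful} at $C$ if $C$ is unobstructed and $[d\M]$ is nonzero on every neighborhood of $dC$. Then $\lambda$ is unique. Generic families are faithful, by Lemma \ref{L.dim}. By (P1), a family which contains a faithful subfamily is faithful, and has the same $\lambda$.

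Near small discs $D$ any family is a product, so the fields $\xi_i$ can be taken independent of the base. The same regluing therefore applies to $X$ and to any finite number of families through it. Choose $A$ for $X$ as in Proposition \ref{P.generic}(i). Choose $a$ such that every $a/m$ satisfies (ii), both for $X$ and for these families. Put $A'=A\oplus\cx a$. Since generic slices accumulate at the origin, the family over $A'$ is faithful at $C$. For the same reason, each enlarged family over $B\times A'$ is faithful at all curves of the original family which are close to $C$.

For two faithful families, the inclusions
\[
B_1\subset B_1\times A'\supset A'\subset B_2\times A'\supset B_2
\]
show that their constants agree. Call the common value $\lambda(X,C)$. For an arbitrary family, Step 2 over $B\times A'$ shows that $\lambda$ is locally constant. By (P1), it also shows that $\delta$ vanishes near $dC$ if $\lambda(X,C)=0$.

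\smallskip
{\sc Step 4.} \emph{It suffices to prove that $\lambda=0$ for the zero section of $N_L$ over a curve without real points.}
For smooth $C$, deformation to the normal cone replaces $X$ by the normal bundle. Its real part is orientable. So it is classified topologically by its degree, and has the form $N_L$ \cite{BHH}. Real holomorphic structures on a fixed curve and bundle are joined by piecewise analytic paths. Thus $\lambda$ depends only on topological data. By (P3), its vanishing does not depend on $\mathfrak s$.

Suppose that $C$ has a real circle. Shrinking it gives a curve $C_0$ with an isolated real node. This curve has a Real smoothing $S$ with local equation $x^2+y^2=\tau$. The fibers with $\tau>0$ have the type of $C$, and those with $\tau<0$ have one real circle fewer. Let $X'$ be the total space of $K_S(E+\ov E)$, where $E$ is a combination of non-real transverse discs of degree $c_1(C)/2$. For $\tau>0$, the germ $(X',C_\tau)$ has the topological type of $(X,C)$.

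Transport the orientation data to this germ. The bundle $\Theta$ and the isomorphism $\psi$ extend over the real disc bounded by the vanishing circle. So does $\mathfrak s$, after we change it on that circle if necessary. The data therefore extend to a neighborhood of $C_0$. By Step 3 at $C_0$, the constant $\lambda$ is the same for $\tau>0$ and $\tau<0$. Repeating this removes all the real circles.

\smallskip
{\sc Step 5.} \emph{The local model.}
Let $Y=N_L$ over a connected curve $\Si$ without real points, or over a doublet. Let $B=\P^r\times\ov{\P^r}$, so that $\R B=\cx\P^r$, and consider the family $L(1,0)\oplus\bar L(0,1)$. Over $\R B$ it is the Borel construction of $Y$.

Project a real cycle of degree $d$ to the total space of $L$ and take its characteristic polynomial. This is an equivariant map to $H=\bigoplus_{j=1}^dH^0(L^j)$ which vanishes only at $d\Si$. Let $\alpha$ be $t^m$ times the pullback of the Thom class of $H$, where $m,r\ge0$ satisfy $m+\dim_\cx H=r+c_1(d\Si)/2$. Then $\alpha\in H^v_c(\cZ)$ is supported on $K=\R B\times\{d\Si\}$.

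By (P4), the pairings of $\alpha$ with $RGW$ and $RPT$ are $w=\prod_jj^{h^0(L^j)}$ times the localized series at $t=1$. These series agree by \S\ref{S.local}, so $\delta(\alpha)=0$. In the same way, the pairing of $\alpha$ with the virtual class of $d\M$ is $\pm w$.

Take for $D$ the fibers over a pair of conjugate points of $\Si$. The set $|K|\cap D$ is a totally real submanifold, so it has a Stein neighborhood. Perturb the family. By Steps 1 to 3 and Lemma \ref{L.dim}, we then have $\delta=\lambda(Y,\Si)\,[d\M]$ near $K$. Pairing with $\alpha$ gives $0=\pm w\,\lambda(Y,\Si)$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.main}]
Integrating $\mu_i$ over the cycles defines a cohomology class on the Chow variety. Its pullbacks to the two moduli spaces are the two kinds of insertions. The real Chow variety of the class $\beta$ is compact, so the first assertion follows from the last.

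Let $\alpha$ be a class supported on a compact set $K_0$ of admissible real cycles in the class $\beta$. The real points of the Chow variety lie in a Real affine open subset, which we embed as a closed subvariety $Z'\subset\cx^b$. Consider the constant family $X\times\cx^b$. Let $\alpha'$ be the product of $\alpha$ with the pullback of the Thom class of $\R^b$ by $(z,x)\mapsto x-z$. By (P1), $\delta(\alpha')=\pm\delta(\alpha)$. The class $\alpha'$ is supported on the graph $K$ of $K_0$.

The curves in $X$ of degree at most $\deg\beta$ form a bounded family. Containing one of them imposes at least $m+1$ conditions on a hypersurface of degree $m$. So a general Real hypersurface section $D$ of large degree contains none of them, and it meets all of them. The incidence variety
\[
\{(p,z)\in X\times Z'\ :\ p\in D\cap\mathrm{supp}\,z\}
\]
is finite over $Z'$, and hence Stein. By Siu's theorem \cite{Siu}, it has a Stein neighborhood in $X\times\cx^b$. So Proposition \ref{P.generic} applies to $K$, and we may compute $\delta(\alpha')$ in a generic family. There $\delta$ vanishes near every elementary cycle, by Proposition \ref{P.core}. Lemma \ref{L.dim} gives $\delta(\alpha')=0$.
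\end{proof}

\end{document}
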